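\documentclass[11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\gs}{\mathrm{gs}}
\DeclareMathOperator{\TAP}{TAP}
\DeclareMathOperator{\Law}{Law}

\title{Low Maxima of Mean-Field Spin Glasses: Negative Moments and Lower Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

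\begin{document}

\begin{abstract}
Let $Z_N$ be the partition function of the Sherrington--Kirkpatrick model, or of a finite mixture of $p$-spin models with convex covariance, on $\{-1,1\}^N$ with an external field. Talagrand asked for the limit of $(aN)^{-1}\log\Ee Z_N^a$ for every real $a$, and found it for $a\ge0$. We determine it for all $a<0$, at every temperature and every field. It equals the minimum of the Parisi functional over order parameters with values in $[a,1]$. We deduce the rate function for the lower deviations of the free energy and of the ground state energy, and an exponential limit for the conditional undershoot. These deductions exploit log-concavity, which Hashorva and Novikov recently used for high minima of Gaussian processes.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_N$ be a centred Gaussian process on $\Sigma_N=\{-1,1\}^N$, let $h\in\Rr$, and put
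\[
 Z_N=\sum_{\sigma\in\Sigma_N}e^{H_N(\sigma)+h\langle\sigma,\one\rangle},
 \qquad
 M_N=\max_{\sigma\in\Sigma_N}\{H_N(\sigma)+h\langle\sigma,\one\rangle\},
\]
where $\one=(1,\dots,1)$. Throughout, $z$ is a standard normal variable unless it is a variable of integration. Suppose first that $H_N(\sigma)=\langle y,\sigma\rangle$ with $y\sim N(0,sI_N)$. Then $Z_N$ factorises, and for every $a\ne0$
\begin{equation}\label{eq:linear}
 \frac1{aN}\log\Ee Z_N^a=\frac1a\log\Ee\bigl(2\cosh(h+\sqrt s\,z)\bigr)^a .
\end{equation}
By Cram\'er's theorem, the exponents $a>0$ describe the upper deviations of $\log Z_N$ and the exponents $a<0$ describe the lower ones. The sign of $a$ is irrelevant in this computation.

The sign does matter when the spins interact. With independent standard normal couplings $g_{i_1\dots i_p}$, let
\begin{equation}\label{eq:model}
 H_N(x)=\sum_{p=2}^P\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\Rr^N .
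\end{equation}
Its covariance is $N\xi(R(x,x'))$, where $R(x,x')=\langle x,x'\rangle/N$ and $\xi(t)=\sum_p\beta_p^2t^p$. The choice $\xi(t)=\beta^2t^2/2$ gives the Sherrington--Kirkpatrick (SK) model. The limit of $N^{-1}\Ee\log Z_N$ is given by the Parisi formula \cite{Guerra,Tal06,Panchenko}. Talagrand \cite{Tal07} raised the problem of computing
\begin{equation}\label{eq:problem}
 \lim_{N\to\infty}\frac1{aN}\log\Ee Z_N^a
\end{equation}
for every real $a$, and solved it for $a\ge0$. Positive moments were recently used in \cite{CGKLM} to find the upper large deviations of $M_N$.

For $a<0$ there are replica predictions \cite{DFM,PR}, and Guerra's interpolation bounds \eqref{eq:problem} from above. For $h=0$ it was predicted in \cite{DFM} that the limit does not depend on $a<0$. This case is treated in \cite{Tal07,Jagannath}, and it also follows from \cite{CPS}. It says that lower deviations are superexponentially rare. In a nonzero field they do occur at speed $N$. To our knowledge, neither their rate nor the existence of the limit \eqref{eq:problem} was known at low temperature. Results for spherical spins are given in \cite{DZ,HS}. Here we solve the problem for all $a<0$ and all $h$.

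The event $\{M_N\le Nx\}$ says that the Gaussian process $-H_N-h\langle\cdot,\one\rangle$ has a high minimum. For a fixed process on a compact space, Hashorva and Novikov \cite{HN} showed that the convexity of such events, through Pr\'ekopa's theorem, can replace a local analysis of the paths. We use this idea in the second of our two steps. First, a convex functional lies above its affine minorants, and the Pr\'ekopa--Leindler inequality turns a random choice of minorant into an upper bound on negative moments. Applied along a sequence of orthogonal increments in $[-1,1]^N$, this gives the missing bound in \eqref{eq:problem}. Second, log-concavity of the distribution function converts moment asymptotics into a rate function and, by the secant argument of \cite{HN}, into an undershoot law.

The increments are modelled on the iteration of Bolthausen \cite{Bolthausen} and its use by Sellke \cite{Sellke}. The decomposition of $H_N$ along them follows Subag \cite{Subag}. The one deep external input is the generalised TAP correction of Chen, Panchenko and Subag \cite{CPS}.

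Section~2 contains the results and Section~3 their proofs. In the appendix we check that the standard facts on the Parisi equation, and Guerra's bound, remain true for order parameters that change sign.

\section{Main results}

Let $H_N$ be as in \eqref{eq:model}, with $\xi\not\equiv0$, and set $\theta(t)=t\xi'(t)-\xi(t)$. For $\lambda\ge0$, let $\cM_\lambda$ be the set of nondecreasing right-continuous functions $\zeta:[0,1)\to[-\lambda,1]$. It is convex and compact in $L^1$. For a step function $\zeta$, put $\Phi_\zeta(1,x)=\log(2\cosh x)$ and, whenever $\zeta=c$ on $[t,t')$,
\begin{equation}\label{eq:recursion}
 \Phi_\zeta(t,x)=\frac1c\log\Ee\exp\Bigl\{c\,\Phi_\zeta\bigl(t',x+\sqrt{\xi'(t')-\xi'(t)}\,z\bigr)\Bigr\}.
\end{equation}
For $c=0$ the right-hand side is read as an expectation. Lemma~\ref{lem:pde} extends $\Phi_\zeta$ to all of $\cM_\lambda$ by continuity. Define
\begin{equation}\label{eq:parisi}
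 \cP(\zeta)=\Phi_\zeta(0,h)-\frac12\int_0^1t\xi''(t)\zeta(t)\,dt,
 \qquad
 \Lambda(\lambda)=\min_{\zeta\in\cM_\lambda}\cP(\zeta).
\end{equation}
The Parisi formula states that $F(h):=\lim N^{-1}\Ee\log Z_N$ equals $\Lambda(0)$.

Our first result identifies the negative moments.

\begin{theorem}\label{thm:main}
Suppose that $\xi$ is convex on $[-1,1]$. For every $h\in\Rr$ and $\lambda>0$,
\[
 \lim_{N\to\infty}-\frac1{\lambda N}\log\Ee Z_N^{-\lambda}=\Lambda(\lambda).
\]
Every minimiser in \eqref{eq:parisi} equals $-\lambda$ on $[0,q)$ and is nonnegative on $[q,1)$, for some $q\in[0,1)$. Thus $\Lambda(\lambda)$ is the minimum over $q\in[0,1)$ and $\zeta\in\cM_0$ of
\[
 -\frac1\lambda\log\Ee\exp\Bigl\{-\lambda\Phi_\zeta\bigl(q,h+\sqrt{\xi'(q)}\,z\bigr)\Bigr\}
 +\frac\lambda2\theta(q)-\frac12\int_q^1t\xi''(t)\zeta(t)\,dt .
\]
\end{theorem}

The hypothesis covers the SK model and all finite even mixtures. For the ground state, define $\cP^{\gs}(\zeta)$ by \eqref{eq:recursion} and \eqref{eq:parisi} with terminal condition $|x|$. Let $\Lambda^{\gs}(\lambda)$ be its infimum over nondecreasing step functions $\zeta:[0,1)\to[-\lambda,\infty)$, and let $F^{\gs}(h)=\lim N^{-1}\Ee M_N$.

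\begin{theorem}\label{thm:gs}
Suppose that $\xi$ is convex on $[-1,1]$. For every $h\in\Rr$ and $\lambda>0$,
\[
 \lim_{N\to\infty}-\frac1{\lambda N}\log\Ee e^{-\lambda M_N}=\Lambda^{\gs}(\lambda).
\]
\end{theorem}

Our last result describes the lower tail.

\begin{theorem}\label{thm:ldp}
Suppose that $\xi$ is convex on $[-1,1]$. Put $Y_N=\log Z_N$ and
\[
 I(x)=\sup_{\lambda>0}\lambda\{\Lambda(\lambda)-x\}.
\]
\begin{enumerate}
\item[(i)] For every $x\ne F(0)$, we have $-N^{-1}\log\Pp\{Y_N\le Nx\}\to I(x)$.
\item[(ii)] If $h\ne0$, then $F(0)<F(h)$. We have $I(x)=\infty$ for $x<F(0)$, and $0<I(x)<\infty$ for $F(0)<x<F(h)$.
\item[(iii)] Let $F(0)<x<F(h)$ and suppose that $I$ is differentiable at $x$, which excludes at most countably many $x$. Conditionally on $Y_N\le Nx$, the undershoot $Nx-Y_N$ converges in distribution to an exponential variable with rate $-I'(x)$.
\end{enumerate}
The same statements hold with $(M_N,\Lambda^{\gs},F^{\gs})$ in place of $(\log Z_N,\Lambda,F)$.
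\end{theorem}

\begin{remark}
At speed $N$ the disorder can therefore cancel the gain $F(h)-F(0)$ due to the field, but no more. We do not determine the speed of deviations below $F(0)$. Convexity of $\xi$ on $[-1,1]$ is used only in Guerra's bound: the inequality $\liminf_N-(\lambda N)^{-1}\log\Ee Z_N^{-\lambda}\ge\Lambda(\lambda)$ is proved below for every mixture \eqref{eq:model}.
\end{remark}

\begin{example}[SK model at high temperature]
Let $\xi(t)=\beta^2t^2/2$ with $\beta<1$. The function $u$ of Section~\ref{sec:min} then has $u'\le\beta^2<1$. Hence the function $D$ defined there has a single minimum point, and the minimiser jumps directly from $-\lambda$ to $1$. For all $h$ and $\lambda>0$,
\[
 \Lambda(\lambda)=\min_{0\le q\le1}\Bigl\{-\frac1\lambda\log\Ee\bigl(2\cosh(h+\beta\sqrt q\,z)\bigr)^{-\lambda}
 +\frac{\beta^2}4\bigl((1-q)^2+\lambda q^2\bigr)\Bigr\}.
\]
The first term is \eqref{eq:linear} with $a=-\lambda$ and $s=\beta^2q$.
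\end{example}

\section{Proofs}

Fix $\lambda>0$. For a random variable $Y$ write
\[
 \sL[Y]=-\frac1\lambda\log\Ee e^{-\lambda Y}.
\]
This functional is monotone, commutes with adding constants, and can be evaluated successively over independent variables. If $Y\sim N(0,s)$, then $\sL[Y]=-\lambda s/2$.

\subsection{A log-concavity inequality}

The proof of the next lemma differentiates the Pr\'ekopa--Leindler inequality \cite{Prekopa} at an endpoint, a device of Bobkov and Ledoux \cite{BL}.

\begin{lemma}\label{lem:PL}
Let $\gamma=N(0,sI_N)$ with $s>0$. Let $\Psi:\Rr^N\to\Rr$ be convex and $C^1$ with bounded gradient, and let $\pi$ be the probability measure proportional to $e^{-\lambda\Psi}\gamma$. Let $V,w,\psi$ be measurable, with $w$ and $\psi$ bounded, and suppose that
\[
 V(y)\ge\langle y,w(z)\rangle+\psi(z)\qquad\text{for all }y,z\in\Rr^N .
\]
Then, with $\sL$ taken under $\gamma$,
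\[
 \sL[V]\ge\sL[\Psi]+\int\Delta\,d\pi,\qquad
 \Delta(z)=\psi(z)+\langle z,w(z)\rangle-\Psi(z)-\frac{\lambda s}2|w(z)-\nabla\Psi(z)|^2 .
\]
\end{lemma}

\begin{proof}
Put $U(z)=\lambda\Psi(z)+|z|^2/(2s)$ and $\widetilde U(y)=\lambda V(y)+|y|^2/(2s)$. With $w,\psi,\Psi$ evaluated at $z$,
\begin{align*}
 \widetilde U(y)-U(z)-\langle\nabla U(z),y-z\rangle
 &\ge\lambda\{\psi+\langle z,w\rangle-\Psi\}+\lambda\langle w-\nabla\Psi,y-z\rangle+\frac{|y-z|^2}{2s}\\
 &\ge\lambda\Delta(z).
\end{align*}
Let $0<\varepsilon<1$ and $z=(1-\varepsilon)x+\varepsilon y$. Convexity of $U$ gives
$(1-\varepsilon)U(x)\ge(1-\varepsilon)U(z)-\varepsilon\langle\nabla U(z),y-z\rangle$. Hence
\[
 (1-\varepsilon)U(x)+\varepsilon\widetilde U(y)\ge U(z)+\varepsilon\lambda\Delta(z).
\]
The Pr\'ekopa--Leindler inequality yields
$(\int e^{-U})^{1-\varepsilon}(\int e^{-\widetilde U})^{\varepsilon}\le\int e^{-U-\varepsilon\lambda\Delta}$, that is,
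\[
 \varepsilon\lambda(\sL[\Psi]-\sL[V])\le\log\int e^{-\varepsilon\lambda\Delta}\,d\pi .
\]
Since $\Delta$ grows at most linearly, we may divide by $\varepsilon$ and let $\varepsilon\downarrow0$.
\end{proof}

\subsection{The minimising order parameter}\label{sec:min}

Fix a minimiser $\zeta$ of $\cP$ on $\cM_\lambda$ and write $\Phi=\Phi_\zeta$. Let $B$ be a Brownian motion with filtration $(\cF_t)$, and define
\begin{equation}\label{eq:sde}
 dX_t=\xi''(t)\zeta(t)\Phi_x(t,X_t)\,dt+\sqrt{\xi''(t)}\,dB_t,\quad X_0=h,\qquad
 \alpha_t=\Phi_x(t,X_t),\qquad u(t)=\Ee\alpha_t^2 .
\end{equation}
By Lemma~\ref{lem:pde}, $\alpha$ is a martingale, $u$ is strictly increasing, and
\begin{equation}\label{eq:foc}
 \int_0^1\xi''(t)\{u(t)-t\}\{\zeta'(t)-\zeta(t)\}\,dt\ge0\qquad\text{for all }\zeta'\in\cM_\lambda .
\end{equation}
Here and below $\zeta'$ denotes a second order parameter. For $\lambda=0$, conditions of this type appear in \cite{JT}.

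\begin{lemma}\label{lem:structure}
There is $q\in[0,1)$ such that $\zeta=-\lambda$ on $[0,q)$ and $\zeta\ge0$ on $[q,1)$. Moreover, $u(q)=q$ and $u(t)>t$ for $0\le t<q$.
\end{lemma}

\begin{proof}
Write $\zeta(t)=-\lambda+\nu([0,t])$, where $\nu$ is a measure on $[0,1]$ of mass $1+\lambda$, and put
\[
 D(t)=\int_t^1\xi''(r)\{u(r)-r\}\,dr .
\]
By Fubini's theorem, \eqref{eq:foc} says that $\nu$ minimises $\int D\,d\nu$ among measures of this mass. So every point of its support minimises $D$.

Let $q=\min\{t:\nu([0,t])\ge\lambda\}$. Then $q$ is in the support of $\nu$, $\zeta<0$ on $[0,q)$, and $\zeta\ge0$ on $[q,1)$. Since $u(1)=\Ee\tanh^2X_1<1$, the point $1$ does not minimise $D$, so $q<1$. Recall that $\xi''>0$ on $(0,1]$. If $q=0$, then $u(0)=0$, because otherwise $D$ would decrease near $0$, and the proof is complete. If $q>0$, then $D'(q)=0$ gives $u(q)=q$.

On $(0,q)$ we have $\zeta<0$ and $\Phi_{xx}>0$. By \eqref{eq:u2}, $\Ee\Phi_{xx}(t,X_t)^2$ is strictly increasing there. As $\xi''$ is nondecreasing, \eqref{eq:u1} shows that $u$ is strictly convex on $[0,q]$. If $u(t)\le t$ for some $t<q$, then $u(r)<r$ on $(t,q)$. This gives $D(t)<D(q)$, which is impossible. Thus $u(t)>t$ on $[0,q)$. It follows that $D>D(q)$ on $[0,q)$, and so $\nu([0,q))=0$.
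\end{proof}

\subsection{The TAP correction}

For $\zeta'\in\cM_0$ and $|a|\le1$, let $\Phi^*_{\zeta'}(t,a)=\inf_x\{\Phi_{\zeta'}(t,x)-ax\}$. For a probability measure $\mu$ on $[-1,1]$ with second moment $q_\mu$, define
\[
 \TAP(\mu)=\inf_{\zeta'\in\cM_0}\Bigl\{\int\Phi^*_{\zeta'}(q_\mu,a)\,\mu(da)-\frac12\int_{q_\mu}^1t\xi''(t)\zeta'(t)\,dt\Bigr\}.
\]
This functional is weakly continuous, hence bounded. Indeed, $\Phi_{\zeta'}(t,x)\ge|x|$ by Jensen's inequality. So $\Phi^*_{\zeta'}(t,\cdot)$ is finite, concave and upper semicontinuous on $[-1,1]$, and therefore continuous. By Lemma~\ref{lem:pde}, $\Phi^*$ is Lipschitz in $(t,\zeta')$, uniformly in $a$. It is thus jointly continuous on a compact set, and the claim follows.

For $m\in[-1,1]^N$, let $\mu_m=N^{-1}\sum_i\delta_{m_i}$. Let $B_n(m,\varepsilon,\delta)$ be the set of $(\sigma^1,\dots,\sigma^n)\in\Sigma_N^n$ such that
\[
 |R(\sigma^j,m)-R(m,m)|<\varepsilon\quad\text{for all }j,\qquad
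 |R(\sigma^j,\sigma^l)-R(m,m)|<\delta\quad\text{for all }j\ne l .
\]
We use the following theorem.

\begin{theorem}[Chen, Panchenko and Subag \cite{CPS}]\label{thm:CPS}
Let $c,\eta>0$. If $\varepsilon,\delta$ are small enough and $n$ is large enough, then for large $N$, with probability at least $1-e^{-cN}$, all $m\in[-1,1]^N$ satisfy
\[
 \Bigl|\frac1{nN}\log\sum_{B_n(m,\varepsilon,\delta)}\exp\Bigl\{\sum_{j\le n}\bigl(H_N(\sigma^j)-H_N(m)\bigr)\Bigr\}-\TAP(\mu_m)\Bigr|<\eta .
\]
\end{theorem}

On $B_n(m,\varepsilon,\delta)$ the average $\bar\sigma$ of the $\sigma^j$ satisfies $|\bar\sigma-m|^2\le N(n^{-1}+\delta+2\varepsilon)$. So the field contributes $h\langle m,\one\rangle$ per replica, up to an arbitrarily small multiple of $N$. Also, the usual net bound for the injective norm of a Gaussian tensor shows that, for $L=L(c)$ large,
\[
 \Pp\Bigl\{\sup_{|x|\le\sqrt N}|\nabla H_N(x)|>L\sqrt N\Bigr\}\le e^{-cN}.
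\]
Bound $Z_N^n$ from below by the sum over $B_n(m,\varepsilon,\delta)$. For any $c,\eta>0$ and large $N$, we obtain an event of probability at least $1-2e^{-cN}$ on which
\begin{equation}\label{eq:good}
 \log Z_N\ge H_N(v)-L\sqrt N\,|v-m|+h\langle m,\one\rangle+N\TAP(\mu_m)-\eta N
\end{equation}
for all $m\in[-1,1]^N$ and all $|v|\le\sqrt N$.

We next bound the correction at the law of $\alpha_q$. The argument is the stochastic control argument of \cite{AC}; see also \cite{Mourrat}.

\begin{lemma}\label{lem:TAP}
We have
\[
 \TAP(\Law(\alpha_q))\ge\Ee\{\Phi(q,X_q)-\alpha_qX_q\}-\frac12\int_q^1t\xi''(t)\zeta(t)\,dt .
\]
\end{lemma}

\begin{proof}
The second moment of $\alpha_q$ is $q$. By continuity it suffices to consider step functions $\zeta'\in\cM_0$. Let $\phi=\log(2\cosh)$, fix $x\in\Rr$, and put
\[
 X'_t=x+\int_q^t\xi''\zeta'\alpha_r\,dr+\int_q^t\sqrt{\xi''}\,dB_r .
\]
By \eqref{eq:pde}, the drift of $\Phi_{\zeta'}(t,X'_t)$ is $\xi''\zeta'\{\alpha_t\partial_x\Phi_{\zeta'}-\frac12(\partial_x\Phi_{\zeta'})^2\}$. Since $\zeta'\ge0$, this is at most $\frac12\xi''\zeta'\alpha_t^2$. Together with Lemma~\ref{lem:pde}(ii), this gives
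\begin{align*}
 \Phi_{\zeta'}(q,x)&\ge\Ee\Bigl\{\phi(X_1')-\frac12\int_q^1\xi''\zeta'\alpha_t^2\,dt\Bigm|\cF_q\Bigr\},\\
 \Phi(q,X_q)&=\Ee\Bigl\{\phi(X_1)-\frac12\int_q^1\xi''\zeta\alpha_t^2\,dt\Bigm|\cF_q\Bigr\}.
\end{align*}
As $\alpha_1=\phi'(X_1)$, convexity gives
\[
 \phi(X_1')-\phi(X_1)\ge\alpha_1\Bigl(x-X_q+\int_q^1\xi''(\zeta'-\zeta)\alpha_t\,dt\Bigr).
\]
Since $\alpha$ is a martingale, it follows that
\[
 \Phi_{\zeta'}(q,x)-\alpha_qx\ge\Phi(q,X_q)-\alpha_qX_q+\frac12\Ee\Bigl\{\int_q^1\xi''(\zeta'-\zeta)\alpha_t^2\,dt\Bigm|\cF_q\Bigr\}.
\]
Take the infimum over rational $x$, take expectations, and subtract $\frac12\int_q^1t\xi''\zeta'$. We obtain the asserted bound plus
\[
 \frac12\int_q^1\xi''(t)\{\zeta'(t)-\zeta(t)\}\{u(t)-t\}\,dt .
\]
This term is nonnegative by \eqref{eq:foc}, applied to the function equal to $-\lambda$ on $[0,q)$ and to $\zeta'$ on $[q,1)$.
\end{proof}

\subsection{Orthogonal increments}

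In this subsection we assume that $q>0$. Put $t_0=0$ and $t_{k+1}=u(t_k)$. By Lemma~\ref{lem:structure}, $t_k$ increases strictly to $q$. Define
\[
 \xi_t(r)=\xi(t+r)-\xi(t)-\xi'(t)r,\qquad
 s_k=\xi'(t_{k+1})-\xi'(t_k),\qquad c_k=\xi_{t_k}(t_{k+1}-t_k).
\]
Direct computation gives
\begin{equation}\label{eq:algebra}
 \xi_{t_k}(t_{k+1}-t_k+r)=c_k+s_kr+\xi_{t_{k+1}}(r),\qquad
 s_kt_{k+1}-c_k=\theta(t_{k+1})-\theta(t_k).
\end{equation}

Fix $K\ge1$ and let $N>K$. A \emph{path} is a sequence $\omega=(x^0,\dots,x^K)$ in $\Rr^N$ with $x^0=h\one$. We write $\omega_k=(x^0,\dots,x^k)$. Let $\Qq$ be the law under which the coordinate sequences $(x^k_i)_{k\le K}$, $i\le N$, are independent copies of $(X_{t_k})_{k\le K}$. Put
\[
 \Psi_k(x)=\sum_{i\le N}\Phi(t_k,x_i),\qquad a^k=\nabla\Psi_k(x^k)\in[-1,1]^N,\qquad a^{-1}=0 .
\]
Each $\Psi_k$ is convex. On $[0,q]$ we have $\zeta=-\lambda$, so $e^{-\lambda\Phi}$ solves the backward heat equation and $X$ is the associated Doob transform. Thus, given $\omega_k$, the increment $x^{k+1}-x^k$ has law
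\begin{equation}\label{eq:kernel}
 \exp\bigl\{-\lambda\Psi_{k+1}(x^k+z)+\lambda\Psi_k(x^k)\bigr\}\,N(0,s_kI_N)(dz).
\end{equation}
Conditional expectations under $\Qq$ are defined for every $\omega_k$ by these kernels.

Apply the Gram--Schmidt procedure to the vectors $a^k-a^{k-1}$, $0\le k\le K$, making a fixed measurable choice in degenerate cases. Normalise the resulting orthogonal vectors $d^k=d^k(\omega_k)$ so that $|d^k|^2=N(t_{k+1}-t_k)$. Set
\[
 e^k(\omega)=d^k+\dots+d^K,\qquad\text{so that}\quad|e^0|^2=Nt_{K+1}\le N .
\]
The martingale $\alpha$ has $\Ee\alpha_{t_k}^2=t_{k+1}$. By the law of large numbers, the Gram matrix of the vectors $(a^k-a^{k-1})/\sqrt N$ converges in $\Qq$-probability to the diagonal matrix with entries $t_{k+1}-t_k>0$. All these vectors are bounded, so
\begin{equation}\label{eq:GS}
 \Ee_\Qq|d^k-(a^k-a^{k-1})|^2=o(N),\qquad N\to\infty .
\end{equation}

The following proposition is the main step.

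\begin{proposition}\label{prop:descent}
There is a number $\Gamma_0$, depending on $N$ and $K$, such that every bounded measurable function $\psi$ of the path satisfies
\[
 \sL\Bigl[\sup_\omega\{H_N(e^0(\omega))+\psi(\omega)\}\Bigr]\ge\Ee_\Qq\psi+\Gamma_0 .
\]
Moreover,
\[
 \lim_{N\to\infty}\frac{\Gamma_0}N=\Phi(0,h)-h\alpha_0-\Ee\{\Phi(t_K,X_{t_K})-\alpha_{t_K}X_{t_K}\}+\frac\lambda2\{\theta(t_K)-c_K\}.
\]
\end{proposition}

\begin{proof}
The polynomial $\xi_{t_k}$ has nonnegative coefficients. Let $H^k$ be a centred Gaussian polynomial on $\Rr^N$ with covariance $N\xi_{t_k}(R(\cdot,\cdot))$. Then $H^0$ has the law of $H_N$. The suprema below are finite convex functions of finitely many Gaussian coefficients, so they are measurable.

We prove by backward induction on $k$ that there is a bounded measurable function $\Gamma_k(\omega_k)$ such that, for every $\omega_k$ and every bounded measurable $\psi$,
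\begin{equation}\label{eq:induction}
 \sL\Bigl[\sup_{\omega\text{ extending }\omega_k}\{H^k(e^k(\omega))+\psi(\omega)\}\Bigr]
 \ge\Ee_\Qq\{\psi\mid\omega_k\}+\Gamma_k(\omega_k).
\end{equation}
For $k=K$ there is only one path, and $H^K(d^K)\sim N(0,Nc_K)$. So \eqref{eq:induction} holds with $\Gamma_K=-\lambda Nc_K/2$.

Let $k<K$ and fix $\omega_k$. Then $d^k$ is fixed, and $e^{k+1}(\omega)\perp d^k$ for every extension $\omega$. By \eqref{eq:algebra}, we have the following identity in law of processes indexed by $x\perp d^k$:
\[
 H^k(d^k+x)\stackrel{d}{=}\chi+\langle y,x\rangle+H^{k+1}(x).
\]
Here $\chi\sim N(0,Nc_k)$, $y\sim N(0,s_kI_N)$ and $H^{k+1}$ are independent. The left-hand side of \eqref{eq:induction} therefore equals $-\lambda Nc_k/2+\sL[V(y)]$, where
\[
 V(y)=\sL\Bigl[\sup_{\omega\text{ extending }\omega_k}\{H^{k+1}(e^{k+1}(\omega))+\langle y,e^{k+1}(\omega)\rangle+\psi(\omega)\}\Bigr]
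\]
and the last $\sL$ acts on $H^{k+1}$ only.

For any $y,z\in\Rr^N$, restrict this supremum to the extensions of $\omega_{k+1}=(\omega_k,x^k+z)$. The induction hypothesis, applied to $\psi+\langle y,e^{k+1}\rangle$, gives
\[
 V(y)\ge\langle y,w^k\rangle+\Ee_\Qq\{\psi\mid\omega_{k+1}\}+\Gamma_{k+1}(\omega_{k+1}),\qquad
 w^k:=\Ee_\Qq\{e^{k+1}\mid\omega_{k+1}\}.
\]
Now apply Lemma~\ref{lem:PL} with $s=s_k$ and $\Psi(z)=\Psi_{k+1}(x^k+z)$. The measure $\pi$ is \eqref{eq:kernel}, $\sL[\Psi]=\Psi_k(x^k)$, and $\nabla\Psi=a^{k+1}$. We obtain \eqref{eq:induction} with
\begin{multline*}
 \Gamma_k=-\frac{\lambda Nc_k}2+\Ee_\Qq\Bigl\{\Gamma_{k+1}+\Psi_k(x^k)-\Psi_{k+1}(x^{k+1})\\
 +\langle x^{k+1}-x^k,w^k\rangle-\frac{\lambda s_k}2|w^k-a^{k+1}|^2\Bigm|\omega_k\Bigr\}.
\end{multline*}
This function does not depend on $\psi$. It is bounded, because $\Phi$ is Lipschitz and the drift in \eqref{eq:sde} is bounded. The induction is complete.

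It remains to evaluate $\Gamma_0$. By \eqref{eq:GS} and the martingale property of $(a^k)$,
\[
 \Ee_\Qq|w^k-(a^{k+1}-a^k)|^2=o(N).
\]
Also $\Ee_\Qq|a^k|^2=Nt_{k+1}$ and $\Ee_\Qq|x^{k+1}-x^k|^2=O(N)$. Summing the recursion, we find
\begin{multline*}
 \lim_{N\to\infty}\frac{\Gamma_0}N=\Phi(0,h)-\Ee\Phi(t_K,X_{t_K})-\frac\lambda2\sum_{k=0}^Kc_k\\
 +\sum_{k=0}^{K-1}\Bigl(\Ee\{(X_{t_{k+1}}-X_{t_k})(\alpha_{t_{k+1}}-\alpha_{t_k})\}-\frac{\lambda s_kt_{k+1}}2\Bigr).
\end{multline*}
By \eqref{eq:sde}, $\Ee\{X_{t_{k+1}}-X_{t_k}\mid\cF_{t_k}\}=-\lambda s_k\alpha_{t_k}$. Hence
\[
 \Ee\{(X_{t_{k+1}}-X_{t_k})(\alpha_{t_{k+1}}-\alpha_{t_k})\}
 =\Ee\{X_{t_{k+1}}\alpha_{t_{k+1}}-X_{t_k}\alpha_{t_k}\}+\lambda s_kt_{k+1}.
\]
By the second identity in \eqref{eq:algebra}, the sums telescope to the stated limit.
\end{proof}

\subsection{The negative moments}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The form of the minimisers is given by Lemma~\ref{lem:structure}. The last formula of the theorem then follows from \eqref{eq:recursion} and $\theta(q)=\int_0^qt\xi''(t)\,dt$. Lemma~\ref{lem:guerra} gives $\sL[\log Z_N]\le N\Lambda(\lambda)$, so it remains to prove the matching lower bound.

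Since $Z_N\ge e^{H_N(\one)+hN}$, we have $\Ee Z_N^{-2\lambda}\le e^{CN}$. By the Cauchy--Schwarz inequality, we can fix $c$ so large that the event on which \eqref{eq:good} fails contributes at most $e^{-\lambda N(\Lambda(\lambda)+1)}$ to $\Ee Z_N^{-\lambda}$. Let $S_N$ be the supremum of the right-hand side of \eqref{eq:good}, without the term $\eta N$, over any fixed set of admissible pairs $(m,v)$. Letting $\eta\downarrow0$, we get
\begin{equation}\label{eq:transfer}
 \liminf_{N\to\infty}\frac{\sL[\log Z_N]}N\ge\min\Bigl\{\Lambda(\lambda)+1,\ \liminf_{N\to\infty}\frac{\sL[S_N]}N\Bigr\}.
\end{equation}

If $q=0$, take $m=v=0$, so that $S_N=N\TAP(\delta_0)$. In this case $\alpha_0=0$, and Lemma~\ref{lem:TAP} gives $\TAP(\delta_0)\ge\cP(\zeta)=\Lambda(\lambda)$, as required.

If $q>0$, fix $K$ and take the pairs $(m,v)=(a^K(\omega),e^0(\omega))$. Then $S_N$ is the supremum in Proposition~\ref{prop:descent} for
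\[
 \psi=h\langle a^K,\one\rangle+N\TAP(\mu_{a^K})-L\sqrt N\,|e^0-a^K| .
\]
By \eqref{eq:GS}, the law of large numbers and the continuity of $\TAP$,
\[
 N^{-1}\Ee_\Qq\psi\longrightarrow h\alpha_0+\TAP(\Law(\alpha_{t_K})).
\]
Consequently, $\liminf_NN^{-1}\sL[S_N]$ is at least
\[
 \Phi(0,h)+\frac\lambda2\{\theta(t_K)-c_K\}+\TAP(\Law(\alpha_{t_K}))-\Ee\{\Phi(t_K,X_{t_K})-\alpha_{t_K}X_{t_K}\}.
\]
As $K\to\infty$, we have $t_K\to q$ and $c_K\to0$. By continuity and Lemma~\ref{lem:TAP}, the last display converges to a limit which is at least
\[
 \Phi(0,h)+\frac\lambda2\theta(q)-\frac12\int_q^1t\xi''(t)\zeta(t)\,dt=\cP(\zeta)=\Lambda(\lambda).
\]
In view of \eqref{eq:transfer}, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gs}]
Let $Z_{N,\beta}$, $\Phi^\beta$ and $\Lambda_\beta$ correspond to $(\beta^2\xi,\beta h)$. Then
\[
 0\le\beta^{-1}\log Z_{N,\beta}-M_N\le\beta^{-1}N\log2 ,
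\]
and Theorem~\ref{thm:main} gives $N^{-1}\sL[\beta^{-1}\log Z_{N,\beta}]\to\beta^{-1}\Lambda_\beta(\lambda/\beta)$.

Let $\zeta$ be a nondecreasing step function with values in $[-\lambda,\beta]$. The function $\beta^{-1}\Phi^\beta_{\zeta/\beta}(t,\beta x)$ satisfies \eqref{eq:recursion} for $(\xi,\zeta)$. Its terminal value is within $\beta^{-1}\log2$ of $|x|$, and the recursion does not increase uniform distances. So $\beta^{-1}\Lambda_\beta(\lambda/\beta)$ is within $\beta^{-1}\log2$ of the infimum of $\cP^{\gs}$ over such $\zeta$. Letting $\beta\to\infty$ proves the theorem. It also shows that
\begin{equation}\label{eq:uniform}
 |\Lambda^{\gs}(\lambda)-\beta^{-1}\Lambda_\beta(\lambda/\beta)|\le\beta^{-1}\log2\qquad\text{for all }\lambda,\beta>0 .\qedhere
\end{equation}
\end{proof}

\subsection{The rate function and the undershoot}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
We first show that
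\begin{equation}\label{eq:range}
 F(0)\le\Lambda(\lambda)\le F(h),\qquad\lim_{\lambda\to\infty}\Lambda(\lambda)=F(0).
\end{equation}
The upper bound holds because $\cM_0\subset\cM_\lambda$. Each $\Phi_{\zeta'}(0,\cdot)$ is even and convex, so $\TAP(\delta_0)=F(0)$. The lower bound is then \eqref{eq:transfer} with $m=v=0$.

For the limit, let $\zeta_0\in\cM_0$ be optimal for $h=0$. For large $\lambda$, define $q$ by $\lambda\xi'(q)\sqrt q=1$, so that $q\to0$. Use $(q,\zeta_0)$ in the last formula of Theorem~\ref{thm:main}. Shifting the Gaussian variable to remove $h$ and applying Jensen's inequality, we get
\[
 \Lambda(\lambda)\le\Ee\Phi_{\zeta_0}\bigl(q,\sqrt{\xi'(q)}\,z\bigr)+\frac{h^2}{2\lambda\xi'(q)}+\frac\lambda2q\xi'(q)-\frac12\int_q^1t\xi''\zeta_0\,dt .
\]
The two middle terms sum to $(h^2+1)\sqrt q/2$, so the right-hand side tends to $F(0)$. By \eqref{eq:uniform}, \eqref{eq:range} also holds for $\Lambda^{\gs}$ and $F^{\gs}$. It follows that $I=\infty$ on $(-\infty,F(0))$, that $I<\infty$ on $(F(0),\infty)$, and that $I(F(h))=0$.

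(i) In both cases $Y_N$ is a convex function of the couplings. By Pr\'ekopa's theorem \cite{Prekopa}, the nonincreasing function
\[
 I_N(x)=-N^{-1}\log\Pp\{Y_N\le Nx\}
\]
is convex. By Helly's theorem, every subsequence has a further subsequence along which $I_N$ converges pointwise to a convex nonincreasing function $J:\Rr\to[0,\infty]$. Gaussian concentration gives $J=0$ on $(F(h),\infty)$. We claim that
\begin{equation}\label{eq:legendre}
 \lambda\Lambda(\lambda)=\inf_x\{\lambda x+J(x)\},\qquad\lambda>0 .
\end{equation}
Markov's inequality gives ``$\le$''. Conversely, for a grid $(x_j)$ of mesh $\delta$ on $[-A,A]$,
\[
 \Ee e^{-\lambda Y_N}\le e^{-\lambda AN}\bigl(1+\Ee e^{-2\lambda Y_N}\bigr)+\sum_je^{-N\{\lambda(x_j-\delta)+I_N(x_j)\}}.
\]
Letting $N\to\infty$, then $A\to\infty$ and $\delta\to0$, gives ``$\ge$''. The infimum in \eqref{eq:legendre} equals $0$ for $\lambda=0$ and $-\infty$ for $\lambda<0$. By Fenchel duality, $I$ is the lower semicontinuous hull of $J$. Hence $J=I$ except possibly at the endpoint $F(0)$ of the domain, which proves (i).

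(ii) Gaussian concentration and (i) give $I(x)\ge(F(h)-x)^2/(2\xi(1))$ for $F(0)<x<F(h)$. It remains to compare $F(h)$ with $F(0)$. For a step function $\zeta'\in\cM_0$, the function $v=\partial_x\Phi_{\zeta'}$ is odd in $x$ and satisfies
\[
 v_t+\tfrac12\xi''v_{xx}=-\xi''\zeta'vv_x\le0\qquad\text{for }x>0 .
\]
On $x>0$ it therefore dominates the solution of the backward heat equation with the same terminal value. Integrating over $[0,|h|]$ and minimising over $\zeta'$, we obtain
\[
 F(h)-F(0)\ge\Ee\bigl\{\phi\bigl(h+\sqrt{\xi'(1)}\,z\bigr)-\phi\bigl(\sqrt{\xi'(1)}\,z\bigr)\bigr\},\qquad\phi=\log(2\cosh).
\]
The right-hand side is positive for $h\ne0$. Letting $\beta\to\infty$ as in the proof of Theorem~\ref{thm:gs} gives the same bound for $F^{\gs}$, with $\phi(x)=|x|$.

(iii) We use the secant argument of \cite{HN}. Fix $r>0$ and a small $\delta>0$. For large $N$, convexity gives
\[
 r\,\frac{I_N(x)-I_N(x+\delta)}\delta\le N\{I_N(x-r/N)-I_N(x)\}\le r\,\frac{I_N(x-\delta)-I_N(x)}\delta .
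\]
Let $N\to\infty$ and then $\delta\downarrow0$. The middle term tends to $-rI'(x)$, so
\[
 \Pp\{Nx-Y_N\ge r\mid Y_N\le Nx\}\longrightarrow e^{rI'(x)}.
\]
Finally, $I'(x)<0$, because $I$ is convex and $I(x)>0=I(F(h))$.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{The Parisi equation with a sign-changing parameter}

For $\lambda=0$ the following facts are standard; see \cite{AC,JT}.

\begin{lemma}\label{lem:pde}
Let $\lambda\ge0$.
\begin{enumerate}
\item[(i)] The map $\zeta\mapsto\Phi_\zeta$ extends to $\cM_\lambda$, with
$\|\Phi_\zeta-\Phi_{\zeta'}\|_\infty\le\xi''(1)\|\zeta-\zeta'\|_1$.
The function $\Phi=\Phi_\zeta$ is even and smooth in $x$, and Lipschitz in $t$ uniformly in $(x,\zeta)$. It satisfies $|\Phi_x|\le1$ and $0<\Phi_{xx}\le1$. Formula \eqref{eq:recursion} holds on every interval where $\zeta$ is constant.
\item[(ii)] Define $X,\alpha,u$ by \eqref{eq:sde}. Then $\alpha_t$ and $\Phi(t,X_t)-\frac12\int_0^t\xi''\zeta\alpha_r^2\,dr$ are martingales, and
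\begin{align}
 u(t)&=u(0)+\int_0^t\xi''(r)\,\Ee\Phi_{xx}(r,X_r)^2\,dr,\label{eq:u1}\\
 \Ee\Phi_{xx}(t,X_t)^2&=\Phi_{xx}(0,h)^2+\int_0^t\xi''(r)\,\Ee\bigl\{(\Phi_{xxx}^2-2\zeta\Phi_{xx}^3)(r,X_r)\bigr\}\,dr .\label{eq:u2}
\end{align}
\item[(iii)] For $\zeta'\in\cM_\lambda$, the right derivative of $\varepsilon\mapsto\cP(\zeta+\varepsilon(\zeta'-\zeta))$ at $0$ is
\[
 \frac12\int_0^1\xi''(t)\{u(t)-t\}\{\zeta'(t)-\zeta(t)\}\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be a step function. By \eqref{eq:recursion}, $\Phi$ is even in $x$, its $x$-derivatives of positive order are bounded, and away from the jumps of $\zeta$
\begin{equation}\label{eq:pde}
 \Phi_t+\tfrac12\xi''(\Phi_{xx}+\zeta\Phi_x^2)=0 .
\end{equation}
With $\mathcal A=\partial_t+\frac12\xi''\partial_{xx}+\xi''\zeta\Phi_x\partial_x$, differentiation gives
\[
 \mathcal A\Phi_x=0,\qquad\mathcal A\Phi_{xx}=-\xi''\zeta\Phi_{xx}^2,\qquad
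 \mathcal A(\Phi_{xx}+\Phi_x^2)=\xi''(1-\zeta)\Phi_{xx}^2\ge0 .
\]
It\^o's formula yields (ii). Since $\Phi_{xx}+\Phi_x^2=1$ at $t=1$, it also yields $|\Phi_x|\le1$ and $\Phi_{xx}+\Phi_x^2\le1$. The Feynman--Kac formula gives
\[
 \Phi_{xx}(t,x)=\Ee\Bigl\{\cosh^{-2}(X_1)\exp\int_t^1\xi''\zeta\,\Phi_{xx}(r,X_r)\,dr\Bigm|X_t=x\Bigr\}>0 .
\]
For $j\ge3$, the function $\mathcal A\partial_x^j\Phi+j\xi''\zeta\Phi_{xx}\partial_x^j\Phi$ equals $\xi''\zeta$ times a polynomial in the $x$-derivatives of orders $3,\dots,j-1$. By induction, every $x$-derivative of positive order is bounded uniformly over step functions in $\cM_\lambda$. By \eqref{eq:pde}, so is $\Phi_t$.

Subtracting the equations \eqref{eq:pde} for two step functions gives
\begin{equation}\label{eq:difference}
 (\Phi_{\zeta'}-\Phi_\zeta)(t,x)=\frac12\int_t^1\xi''(\zeta'-\zeta)\,\Ee\bigl\{\partial_x\Phi_{\zeta'}(r,\widetilde X_r)^2\bigr\}\,dr .
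\end{equation}
Here $\widetilde X$ starts from $x$ at time $t$, and has drift $\frac12\xi''\zeta(\partial_x\Phi_\zeta+\partial_x\Phi_{\zeta'})$ and diffusion coefficient $\sqrt{\xi''}$. This proves the Lipschitz bound in (i) and defines the extension.

By interpolation with the uniform derivative bounds, $L^1$ convergence of $\zeta$ implies uniform convergence of every $x$-derivative of $\Phi_\zeta$. The drifts are uniformly Lipschitz, so the diffusions converge too, by Gronwall's inequality. All the integral formulas above therefore pass to general $\zeta,\zeta'$. Finally, (iii) follows from \eqref{eq:difference} with $\zeta+\varepsilon(\zeta'-\zeta)$ in place of $\zeta'$.
\end{proof}

\subsection{The interpolation bound}

The next bound is Guerra's \cite{Guerra}, in the form used for moments in \cite{Tal07}. We give the proof to show that the signs of the parameters play no role.

\begin{lemma}\label{lem:guerra}
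If $\xi$ is convex on $[-1,1]$, then $\sL[\log Z_N]\le N\cP(\zeta)$ for all $N$ and all $\zeta\in\cM_\lambda$.
\end{lemma}

\begin{proof}
By continuity we may assume that $\zeta=\zeta_l$ on $[q_l,q_{l+1})$, where
\[
 0=q_0\le q_1\le\dots\le q_{k+1}=1,\qquad-\lambda=\zeta_0\le\zeta_1\le\dots\le\zeta_{k+1}=1 .
\]
Let $y_l\sim N(0,(\xi'(q_{l+1})-\xi'(q_l))I_N)$, $0\le l\le k$, be independent of each other and of $H_N$. For $s\in[0,1]$ put
\[
 f_{k+1}=\log\sum_\sigma\exp\Bigl\{\sqrt s\,H_N(\sigma)+\sqrt{1-s}\sum_l\langle y_l,\sigma\rangle+h\langle\sigma,\one\rangle\Bigr\},\qquad
 f_l=\frac1{\zeta_l}\log\Ee_le^{\zeta_lf_{l+1}}.
\]
Here $\Ee_l$ integrates $y_l$ for $l\ge1$, and $\Ee_0$ integrates $(y_0,H_N)$. Then $\varphi(s)=f_0/N$ satisfies $\varphi(1)=\sL[\log Z_N]/N$ and $\varphi(0)=\Phi_\zeta(0,h)$.

Let $W_l=e^{\zeta_l(f_{l+1}-f_l)}$, and let $\nabla$ denote the gradient with respect to a function of $\sigma$ added to the exponent. Each $G_l=\nabla f_l$ is a probability measure on $\Sigma_N$, and
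\[
 \nabla^2f_{k+1}+G_{k+1}^{\otimes2}=\operatorname{diag}G_{k+1},\qquad
 \nabla^2f_l+\zeta_lG_l^{\otimes2}=\Ee_l\bigl\{W_l(\nabla^2f_{l+1}+\zeta_lG_{l+1}^{\otimes2})\bigr\}.
\]
Write $\langle\cdot\rangle_l=\Ee\{W_0\cdots W_{l-1}G_l^{\otimes2}(\cdot)\}$, which is an average with respect to a probability measure on pairs. Consider a Gaussian term with covariance $vNC(R)$ that is integrated by $\Ee_j$. Gaussian integration by parts and the last display show that the derivative of $f_0/N$ in $v$ is
\[
 \frac12\Bigl(C(1)-\sum_{l>j}(\zeta_l-\zeta_{l-1})\langle C(R)\rangle_l\Bigr).
\]
Summing over $H_N$ and the $y_j$, we get
\[
 \varphi'(s)=-\frac12\theta(1)-\frac12\sum_{l=1}^{k+1}(\zeta_l-\zeta_{l-1})\bigl\langle\xi(R)-R\xi'(q_l)\bigr\rangle_l .
\]
Convexity gives $\xi(R)-R\xi'(q_l)\ge-\theta(q_l)$. Summation by parts now yields
\[
 \varphi'(s)\le-\frac12\sum_{l=0}^k\zeta_l\{\theta(q_{l+1})-\theta(q_l)\}=-\frac12\int_0^1t\xi''(t)\zeta(t)\,dt .\qedhere
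\]
\end{proof}

\end{document}
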